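\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{iritani}{Theorem (Iritani)}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bS}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Quantum Cohomology of Smooth Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The quantum cohomology ring of a smooth projective variety deforms the cup product by counts of rational curves. Its existence is settled, but generators and relations are known only for rather special varieties. The model case is the variety of complete flags in $\C^n$. Givental and Kim \cite{GK} predicted that its relations are the coefficients of the characteristic polynomial of a tridiagonal matrix, and Ciocan-Fontanine \cite[Theorem 4]{CF} proved this with hyper-quot schemes.

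That theorem was extended to $G/B$ by Kim \cite{Ki}, and to $G/P$ by Peterson (see \cite{Ch1} for a proof). Rietsch \cite{R} recast the result as the Jacobi ring of a function on the Langlands dual flag variety. Chow \cite{Ch2} proved the corresponding statement for the quantum connection, and \cite{HLYZZ} treats the big quantum cohomology of $G/P$. Much less is known for Schubert varieties, whose spaces of rational curves are obstructed. Li, Song, Xiong and Yang \cite{LSXY} computed the ring for smooth Schubert divisors in the complete flag variety. Chen and Kalashnikov \cite{CK} did so for a class of Fano Schubert varieties of type A that are quiver flag varieties. Li, Rietsch and Yang \cite[Conjecture 1.4]{LRY} conjecture that a Lie-theoretic superpotential gives the answer for smooth Fano Schubert varieties of finite type.

Here we give a presentation for \emph{every smooth Schubert variety in every partial flag variety of every Kac--Moody group}. There is no Fano hypothesis, and the result covers the big equivariant quantum cohomology and the quantum connection. The proof uses no classification of smooth Schubert varieties. We write down a logarithmic Jacobi ring on a dual Schubert cell, and identify its classical limit with the cohomology ring by a degree count. We then show that a connection with this classical limit is determined, up to a change of variables, once it admits shift operators.

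Our superpotential extends Rietsch's, and the idea of doing this for Schubert varieties belongs to \cite{LRY}. We have not compared our function with theirs term by term, so we do not claim their conjecture in its literal form. The use of shift operators to prove a mirror theorem, and the form that the theorem takes without a Fano hypothesis, come from Iritani's work on toric varieties \cite{I1,I2}. Recognizing a solution by its poles goes back to Givental \cite{G}. We work over $\C$. Outside the Fano case our presentation contains a formal change of variables, for which we give a recursion but no closed formula.

\section*{Notations and Statements of Results}

We first recall some standard facts; our general reference is \cite{Ku}.

Let $G$ be the Kac--Moody group of a generalized Cartan matrix indexed by a finite set $I$, with simple roots $\alpha_i$ and Weyl group $W$. Let $\rho$ and $\rho^\vee$ be the sums of the fundamental weights and coweights. Let $P$ be the parabolic subgroup attached to any subset $J\subset I$, and $W^J$ the set of minimal coset representatives. Fix $w\in W^J$ such that the Schubert variety $X=X_w\subset G/P$ is smooth, and put $\ell=\ell(w)=\dim X$. After shrinking $I$, we may assume that every $s_i$ occurs in $w$.

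Let $T$ be the torus whose characters form the root lattice. Put $\ft=\operatorname{Lie}T$, $r=|I|$ and $t_i=\alpha_i$, so that $\cO(\ft)=\C[t]$. The fixed points of $T$ in $X$ form the set $V=\{v\in W^J\mid v\le w\}$. Write $H=H_T^*(X;\C)$, graded by half the topological degree.

The coroots $\alpha_i^\vee$, $i\notin J$, form a basis of $H_2(X;\Z)$ and generate the effective cone. Let $q_i$ be the corresponding variables, with $\deg q_i=-K_X\cdot\alpha_i^\vee$, and set $q_j=1$ for $j\in J$. The letters $\lambda,\mu$ denote classes in $H^2(X)$, that is, weights vanishing on the $\alpha_j^\vee$ for $j\in J$. We choose the sign of the action and the equivariant lifts so that $\lambda$ restricts to $\lambda_v=v\lambda-\lambda$ at $v$. Put $D_\lambda q^d=\langle\lambda,d\rangle q^d$. Let $\Inv(v)$ be the set of positive coroots that $v$ makes negative. For a real coroot $\beta$, let $\beta^\vee$ be the corresponding root.

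Fix a reduced word $w^{-1}=s_{i_1}\cdots s_{i_\ell}$. Then $\Inv(w)$ consists of the coroots $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}^\vee$. Let $C$ be the set of $k$ for which $ws_{\beta_k}$ lies in $V$ and has length $\ell-1$.

\smallskip
\textbf{Facts: 1.} For $v\in V$ and $\beta\in\Inv(v)$, a $T$-stable curve joins $v$ to the point $u<v$ with $uW_J=vs_\beta W_J$. There are no other $T$-stable curves. We call this curve an \emph{edge}, going up from $u$ and down from $v$, with \emph{label} the positive root $\alpha=-v\beta^\vee$. Its tangent weights are $\alpha$ at $u$ and $-\alpha$ at $v$, and $\lambda_u-\lambda_v=\langle\lambda,\beta\rangle\alpha$. Since $X$ is smooth, exactly $\ell$ edges meet at each fixed point. They account for all the tangent weights there, and their labels are pairwise non-proportional.

\textbf{2.} $H$ is the ring of families $(f_v)\in\C[t]^V$ such that $\alpha$ divides $f_u-f_v$ for each edge \cite{GKM}.

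\textbf{3.} If $\lambda$ is ample, then $\langle\lambda_v-\lambda_u,v\rho^\vee\rangle>0$ for $u\ne v$. So the $\lambda_v$ are distinct, and no three of them are collinear.

\textbf{4.} The classes of the $\beta_k$, $k\in C$, form a basis of $H_2(X;\Z)$. Indeed, by Chevalley's formula and Poincar\'e duality they are dual to the Schubert divisors.
\smallskip

Let $\check G$ be the simply connected (derived) Kac--Moody group of the transposed matrix. Write $\fg$ for its Lie algebra, $e_{\pm i}$ for the Chevalley generators, $\check B$ for the Borel subgroup, and $N_\pm$ for the unipotent subgroups. The real roots of $\fg$ are the real coroots of $G$. A cocharacter $b$ of $T$ is a character of $\check B$, and a point $t\in\ft$ is a character of $\fb=\operatorname{Lie}\check B$. Put $\dot s_i=\exp(-e_i)\exp(e_{-i})\exp(-e_i)$. The elements
\[
g=\exp(c_1e_{i_1})\dot s_{i_1}\cdots\exp(c_\ell e_{i_\ell})\dot s_{i_\ell}
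\]
identify the Schubert cell $Y=\check Bw^{-1}\check B/\check B$ with $\operatorname{Spec}\C[c_1,\dots,c_\ell]$. For $v\le w$ in $W$, put $O_v=N_-v^{-1}\check B/\check B$ and $R_v=Y\cap O_v$. The stratum $R_v$ is smooth of codimension $\ell(v)$.

On the open stratum $R_e$, write $g=ng'$ with $n\in N_-$ and $g'\in\check B$. Put $\Delta_b(g)=b(g')$, and write $\Delta_i$ when $b$ is the $i$th fundamental coweight. For dominant $b$ this is a polynomial on $Y$. Put $\psi_i(g)=\psi_i(n)$, where $\psi_i$ is the additive character of $N_-$ with $\psi_i(\exp ae_{-j})=\delta_{ij}a$. The \emph{superpotential} is
\[
F=\sum_{k\in C}c_k+\sum_{i\in I}q_i\psi_i-\sum_{i\in I}t_i\log\Delta_i .
\]
Let $\cL$ be the module of vector fields on $Y$ of the form $g\mapsto x(g)\cdot g\check B$, with $x\in\C[c]\otimes\fn_-$.

\begin{lemma}
(i) There is a grading with all $\deg c_k\ge1$ for which $dF$ is homogeneous of degree $1$.

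(ii) $\cL$ is free of rank $\ell$ and closed under brackets, and $\theta(F)\in\C[c,t,q]$ for all $\theta\in\cL$.
\end{lemma}

Thus the graded ring
\[
A=\C[c,t,q]\big/\bigl(\theta(F)\mid\theta\in\cL\bigr)
\]
has $\ell$ defining relations. Put $p_\lambda=\lambda_w+\sum_{k\in C}\langle\lambda,\beta_k\rangle c_k$.

\begin{theorem}
There is an isomorphism of graded $\C[t]$-algebras $A/(q)\cong H$ taking $p_\lambda$ to $\lambda$.
\end{theorem}

Choose homogeneous polynomials $\varphi_1,\dots,\varphi_N\in\C[c]$ whose classes form a $\C[t]$-basis of $H$. Take variables $\epsilon_j$ of degree $1-\deg\varphi_j$, and put
\[
\Phi=\sum_j\epsilon_j\varphi_j,\qquad
\mathcal A=\C[c,t][[q,\epsilon]]\big/\bigl(\theta(F+\Phi)\mid\theta\in\cL\bigr).
\]
By Lemma 1, $\bigwedge^\bullet\cL^\vee$ is a subcomplex of the de Rham complex of $R_e$, and it contains the forms $d\log\Delta_b$. Let $\Omega$ generate its top term. Take one more variable $z$, of degree $1$. Let $\mathcal E$ be the top cohomology of
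\[
z\,d+d\bigl(F+\Phi+z\log\Delta_{\rho^\vee}\bigr)\wedge
\]
on this complex, with coefficients in $\C[t,z]$ and completed in $(q,\epsilon)$. We write $f$ for the class of $f\Omega$, so that $\mathcal E/z\mathcal E=\mathcal A$. Let $\partial_\lambda$ be the derivation with $\partial_\lambda c_k=\langle\lambda,\beta_k\rangle c_k$, and put
\[
\nabla_\lambda=zD_\lambda+z\partial_\lambda+p_\lambda+\partial_\lambda\Phi,\qquad
\nabla_j=z\frac{\partial}{\partial\epsilon_j}+\varphi_j .
\]

\textbf{Definition.} A free $\C[t,z][[q]]$-module $E$ with a finite homogeneous basis is \emph{admissible} if it has the following structures.

(a) Commuting operators $\nabla_\lambda$, linear in $\lambda$ and homogeneous of degree $1$, with $\nabla_\lambda(fm)=zD_\lambda(f)m+f\nabla_\lambda m$. Their joint eigenvalues on $E/(q)E$ are the $\lambda_v$, $v\in V$.

(b) A graded isomorphism $E/(z,q)E\cong H$ under which $\nabla_\lambda$ is multiplication by $\lambda$.

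(c) For each fundamental coweight $b$, a homogeneous bijection $\bS_b$ of $E[q^{-1}]$ that commutes with the $\nabla_\lambda$ and satisfies $\bS_b(f(t,z,q)m)=f(t-zb,z,q)\bS_bm$.

\begin{theorem}
The module $\mathcal E$ is free over $\C[t,z][[q,\epsilon]]$ with basis $\varphi_1,\dots,\varphi_N$, and the operators $\nabla_\lambda,\nabla_j$ act on it. The module $\mathcal E/(\epsilon)\mathcal E$ is admissible, with $\bS_bf(t)=\Delta_b\,f(t-zb)$.
\end{theorem}

Let $*_\tau$ be the big equivariant quantum product of $X$ at a formal point $\tau\in H$. Let $S_\tau$ be Givental's fundamental solution \cite{G}. It is characterized by $S_0\equiv1\bmod (q)$ and
\[
z\partial_aS_\tau=S_\tau\circ(a*_\tau)\quad(a\in H),\qquad
(zD_\lambda+\lambda)S_\tau=S_\tau\circ(zD_\lambda+\lambda*_\tau).
\]
Put $K=\C(t,z)$, and embed $H[z]$ in $K^V$ by restriction to the fixed points. For a cocharacter $b$, put $d_v(b)=b-v^{-1}b\in H_2(X;\Z)$ and
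\[
\gamma_{b,v}=\prod_{\chi}\frac{\prod_{k\le0}(\chi+kz)}{\prod_{k\le-\chi(b)}(\chi+kz)},
\]
where $\chi$ runs over the tangent weights at $v$ and $k$ over the integers.

\begin{theorem}
Let $E$ be admissible. There is a $\C[t,z][[q]]$-linear map $L=(L_v):E\to K[[q]]^V$ with $L_v\nabla_\lambda=(zD_\lambda+\lambda_v)L_v$, which induces an isomorphism $E/(q)E\cong H[z]$ lifting (b). There are constants $\nu(b)\in\C^*$ and $\kappa\in(\C^*)^{I\setminus J}$ such that
\[
(L_v\bS_bm)(t)=\nu(b)\,(\kappa q)^{d_v(b)}\,\gamma_{b,v}\,(L_vm)(t-zb).
\]
If $\kappa=1$, then $S_0^{-1}L$ maps $E$ into $H[z,z^{-1}][[q]]$.
\end{theorem}

We can now state the main result.

\begin{theorem}
Let $X$ be any smooth Schubert variety in a Kac--Moody flag variety $G/P$.

(i) There is a series $\tau\in H[[q,\epsilon]]$, homogeneous of degree $1$ and congruent to $\sum\epsilon_j\varphi_j$ modulo $(q)+(\epsilon)^2$, such that $\varphi_j\mapsto\partial\tau/\partial\epsilon_j$ is an isomorphism of $\C[t][[q,\epsilon]]$-algebras
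\[
\mathcal A\;\cong\;\bigl(H[[q,\epsilon]],*_\tau\bigr).
\]
Moreover, $(\mathcal E,\nabla)$ is isomorphic to the pull-back by $\tau$ of the quantum connection of $X$.

(ii) There are unique series $\epsilon_j(q)\in(q)\C[t][[q]]$ with $\tau(q,\epsilon(q))=0$. The small equivariant quantum cohomology ring of $X$, completed in $q$, is
\[
\C[c,t][[q]]\Big/\Bigl(\theta\bigl(F+\textstyle\sum_j\epsilon_j(q)\varphi_j\bigr)\Bigm|\theta\in\cL\Bigr).
\]

(iii) If $X$ is Fano, neither correction nor completion is needed: $QH_T^*(X)\cong A$.
\end{theorem}

\textbf{Remarks: 1.} The map $\epsilon\mapsto\tau$ is an invertible change of coordinates, so (i) describes the whole big quantum cohomology.

\textbf{2.} Let $X$ be the variety of complete flags in $\C^n$. By (4) below, a point of $\operatorname{Spec}A$ is a traceless tridiagonal matrix $\xi$, with $-q_i$ above the diagonal and $1$ below it, together with a $\xi$-stable flag having the eigenvalues prescribed by $t$. A factorization of the characteristic polynomial determines this flag polynomially \cite{Ko}. So at $t=0$ the relations are the coefficients of that polynomial. Expanding along the last column gives the recursion of \cite[Theorem 4]{CF}.

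\textbf{3.} Take $I=\{1,2\}$, $J=\emptyset$, $w=s_1s_2$ and $m=-\langle\alpha_2,\alpha_1^\vee\rangle$. Then $X$ is the Hirzebruch surface $\mathbb F_m$. At $t=0$ we have $F=c_1+c_2+q_2/c_1+q_1c_1^m/c_2$, and the relations are those of Batyrev \cite{Ba}:
\[
c_2^2=q_1c_1^m,\qquad c_1(c_1+mc_2)=q_2 .
\]
For $m\ge3$ and general $q$ they have $m+2$ solutions, while $H$ has rank $4$. Hence (iii) is false without the Fano hypothesis.

\section*{Proofs}

\textbf{Proof of Lemma 1.} Regard $h=-K_X-\rho$ as a weight. For $v\in V$, let $\delta_v$ be the sum of the labels of the edges going up from $v$. The labels of the edges going down from $v$ add up to $\rho-v\rho$. The sum of all tangent weights at $v$ is $v(-K_X)$ plus a term independent of $v$. Since $\delta_w=0$, we obtain
\begin{equation}
\delta_v=vh-wh .
\end{equation}
Let $\beta\in\Inv(w)$ define the edge from $u$ to $w$, with label $\alpha$. Then
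\[
\langle h,\beta\rangle\alpha=ws_\beta h-wh=\delta_u+(u\rho-ws_\beta\rho).
\]
As $u\le ws_\beta$, the right side is a nonzero sum of positive roots. It equals $\alpha$ if $\beta=\beta_k$ with $k\in C$. Hence $\langle h,\beta_k\rangle\ge1$ for all $k$, with equality for $k\in C$.

The adjoint torus of $\check G$ acts on $Y$, and $\partial_\lambda$ is one of the vector fields of this action. The functions $c_k,\psi_i,\Delta_b$ have weights $\beta_k$, $-\alpha_i^\vee$, $b-w^{-1}b$. Give a function of weight $\gamma$ the degree $\langle h,\gamma\rangle$. Then each $q_i\psi_i$ has degree $1$, and (i) follows.

For $v\in W$, let $\fn_v$ and $\fn_v^-$ be spanned by the root vectors $e_\beta$ and $e_{-\beta}$ respectively, with $\beta\in\Inv(v)$. Put $\fn'_v=\fn_-\cap v^{-1}\fn_-$, so that $\fn_-=\fn_v^-\oplus\fn'_v$. Let $N_v$ and $N'_v$ be the corresponding groups. The subalgebra $\fn'_v\oplus\fn_v=v^{-1}\fn_-$ is normalized by $N_v$. Therefore
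\begin{equation}
\fg=\fn'_v\oplus\fn_v\oplus\Ad(g)\fb\qquad\text{for }g\in N_v\dot v^{-1}.
\end{equation}
Take $v=w$, and consider pairs of polynomial maps $x:Y\to\fn_-$ and $x':Y\to\fn_w$ with $x'-x\in\Ad(g)\fb$. By (2), such a pair is freely determined by the $\fn_w^-$-component of $x$. The vector field $\theta$ defined by $x$ (equivalently by $x'$) determines the pair, because $x=\theta(n)n^{-1}$ on $R_e$. So $\cL$ is free, with a basis of weights $\beta_1,\dots,\beta_\ell$. The last formula and the Maurer--Cartan equation show that $\cL$ is closed under brackets.

A coroot of degree $1$ is not a sum of two elements of $\Inv(w)$. Hence $\sum_{k\in C}c_k$ is a character of $N_w$. Let $\eta_w$ be its differential, and let $\psi_q$ denote $\sum q_i\psi_i$ or its differential. Then
\begin{equation}
\theta(F)=\eta_w(x')+\psi_q(x)-t\bigl(\Ad(g^{-1})(x'-x)\bigr),
\end{equation}
which is a polynomial. \qed

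\smallskip
By (3), $\operatorname{Spec}A$ is the locus where there is a linear form $\xi$ on $\fg$ with
\begin{equation}
\xi|_{\fn_-}=-\psi_q,\qquad \xi|_{\fn_w}=\eta_w,\qquad \xi|_{\Ad(g)\fb}=t\circ\Ad(g^{-1}).
\end{equation}
At a point $g\in R_v$, the fibre of $\cL$ maps onto the tangent space of $R_v$. The kernel is $\fn_-\cap\Ad(g)\fb$, an $N_-$-conjugate of $\fn_v^-$, and on it (3) equals $\psi_q(x)$. So $\operatorname{Spec}A$ meets $R_v$ only where $q_i=0$ for all $i$ with $\alpha_i^\vee\in\Inv(v)$. This has two consequences. First, $\operatorname{Spec}A[q^{-1}]$ lies over $R_e$, so that
\begin{equation}
\Delta_b\text{ is a unit in }A[q^{-1}].
\end{equation}
Second, $Z=\operatorname{Spec}A/(q)$ meets $R_v\times\ft$ only for $v\in V$.

Let $v\in V$. The function $\psi_0=\sum_{j\in J}\psi_j$ descends from $N_-$ to $O_v$. For dominant $b$, let $\Delta_b^v(g)$ be the coefficient of the extremal vector of weight $v^{-1}b$ in the image under $g$ of the highest weight vector of weight $b$. It is $N_-$-invariant over the closure of $O_v$ and has no zero on $R_v$. If $b$ is strictly dominant, it vanishes on the boundary of $R_v$. Its weight is $v^{-1}b-w^{-1}b$, so (1) gives
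\begin{equation}
\deg\Delta_b^v=\delta_v(b).
\end{equation}
By (3), the scheme $Z_v=Z\cap(R_v\times\ft)$ is the critical scheme, relative to $\ft$, of
\[
F_v=\sum_{k\in C}c_k+\psi_0-\sum_it_i\log\Delta_i^v .
\]
The field $\partial_\lambda$ is tangent to $R_v$ and kills $\psi_0$. Hence
\begin{equation}
\partial_\lambda F_v=p_\lambda-\lambda_v,\qquad\text{and so}\qquad p_\lambda=\lambda_v\ \text{ on }Z_v .
\end{equation}

The main technical step describes how the $Z_v$ fit together.

\begin{lemma}
Let $a\in Z_v$ be a nondegenerate critical point of $F_v$, lying over $t_0\in\ft$.

(i) If no label of an edge going down from $v$ vanishes at $t_0$, then $Z=Z_v$ near $a$.

(ii) Let $\alpha$ be the label of an edge going down from $v$ to $u$, and let $t_0$ be a general point of $\{\alpha=0\}$. Near $a$, the scheme $Z$ is a normal crossing of $Z_v$ and one other smooth branch, and they meet along the reduced divisor $\{\alpha=0\}$ of $Z_v$. Away from this divisor the other branch coincides with $Z_u$. On that branch, $\Delta_b^u$ vanishes along the divisor to order $\alpha(b)$.
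\end{lemma}

\begin{proof}
We first study a model. Let $(y,\eta,t)\in N_v\times\fn_v^*\times\ft$ and $g=y\dot v^{-1}$. By (2) there is a unique $\xi\in\fg^*$ that restricts to $-\psi_0$, $\eta$ and $t\circ\Ad(g^{-1})$ on the three summands. Let $M$ be the scheme on which $\xi|_{\fn_-}=-\psi_0$. Since $v\in W^J$, its equations are $\xi(e_{-\gamma})=0$ for $\gamma\in\Inv(v)$. They hold when $y=1$.

Differentiate the identity $\xi(\Ad(y)e_{-\gamma})=0$. The Jacobian matrix of the equations with respect to $y$, at $y=1$, then has entries $-\xi([e_\beta,e_{-\gamma}])$, with $\beta,\gamma\in\Inv(v)$. At $y=1$ the form $\xi$ kills $v^{-1}\fn_+$. So the matrix is triangular if $\Inv(v)$ is ordered by the height of $v\beta$. Its diagonal entries are, up to sign, the labels of the edges going down from $v$. Under the hypothesis of (i), $M$ is therefore $\{y=1\}$ near any point $(1,\eta,t_0)$.

In case (ii), exactly one diagonal entry vanishes, say the one indexed by $\beta$. Use the other equations to eliminate all root coordinates of $y$ except $y_\beta$. The remaining equation is $y_\beta f=0$, where $f|_{y_\beta=0}$ is $\alpha$ times a unit. So $M$ is a normal crossing of $\{y=1\}$ and a smooth branch $M'=\{f=0\}$, along $D=\{y=1,\ \alpha=0\}$. This holds for every $\eta$.

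A point of $M'\setminus D$ lies over a stratum $O_{u'}$ with $u'\in V$ and $u'<v$. View $\eta$ as a right-invariant $1$-form on $N_v$. The computation (7), with $\eta$ in place of $\eta_w$, gives $\eta(\partial_\lambda)=\lambda_{u'}-\lambda_v$ at this point. The left side vanishes on $D$. As $t_0$ is general in $\{\alpha=0\}$, near $(1,\eta,t_0)$ this forces $\lambda_{u'}-\lambda_v$ to be proportional to $\alpha$. By Fact 3, $u'=u$.

Thus $\Delta_b^u$ has no zero on $M'\setminus D$, and on $M'$ it equals $y_\beta^k$ times a unit. The integer $k$ is constant along $D$, so we may compute it at $\eta=0$. That point is fixed by the torus generated by the $\partial_\lambda$, and this torus preserves $M$. Hence the unit has weight zero. The $\partial_\lambda$-weights of $\Delta_b^u$ and $y_\beta$ are $\langle\lambda,\beta\rangle\alpha(b)$ and $\langle\lambda,\beta\rangle$, so $k=\alpha(b)$.

We now return to $Z$. Near $a$, write $g\check B=ny\dot v^{-1}\check B$ with $n\in N'_v$ and $y\in N_v$. Let $Z'\subset Y\times\ft$ be defined by (4) at $q=0$, with $\fn_-$ replaced by $\fn'_v$. Near $a$ we have $\fn'_v+\fn_w+\Ad(g)\fb=\fg$, since $Y$ is transverse to $O_v$. So $\xi$ is unique, and $Z'$ is cut out by $\dim R_v$ equations. On $\{y=1\}$ these are the equations of $Z_v$. By nondegeneracy, $Z'$ is smooth and $(y,t)$ are local coordinates on it.

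On $Z'$, the form $\xi\circ\Ad(n)$ is the one attached above to a point $(y,\eta(y,t),t)$. So $Z$ is locally the intersection of $M$ with the graph of $\eta(y,t)$. The Jacobian along $y=1$ is unchanged by restriction to this graph. The functions $\Delta_b^u$ on $Z$ and on $M$ differ by a unit. All the assertions follow.
\end{proof}

\textbf{Proof of Theorem 1.} We prove the following by descending induction on $v\in V$:
\begin{quote}
The closure $\overline Z_v$ maps isomorphically onto $\ft$, and $Z_v$ is its open part where no label of an edge going up from $v$ vanishes.
\end{quote}
In particular, all points of $Z_v$ are then nondegenerate.

The case $v=w$ is clear. If $v=ws_{\beta_k}$ with $k\in C$, then $R_v$ is the punctured $c_k$-axis. On it $\psi_0$ vanishes for reasons of weight, and $dF_v=d(c_k-\alpha\log c_k)$, where $\alpha$ is the label of the edge. The assertion follows.

Suppose now that $\ell(v)\le\ell-2$. Let $\Gamma$ be the closure of an irreducible component of $Z_v$. It has dimension at least $r$, and it is a cone for our positive grading of $\C[c,t]$. Let $b$ be strictly dominant. The zero set of $\Delta_b^v$ on $\Gamma$ contains the vertex, has pure codimension one, and is covered by the $Z_{v'}$ with $v'>v$. By (7), $\lambda_v=\lambda_{v'}$ on $\Gamma\cap Z_{v'}$. By induction this intersection has dimension at most $r-1$. Hence $\dim\Gamma=r$, and each component of the zero set is the part of some $\overline Z_{v'}\cong\ft$ lying over a hyperplane.

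By Lemma 2, this hyperplane is $\{\alpha=0\}$ for an edge from $v$ to $v'$ with label $\alpha$. The same lemma shows that $Z_v$ is generically reduced along $\Gamma$, and that $\Delta_b^v$ vanishes to order $\alpha(b)$. Conversely, take any edge from $v$ up to $v'$. Its label is not proportional to the label of an edge going up from $v'$. So Lemma 2(ii) applies, and the edge arises from exactly one $\Gamma$. The labels going up from $v$ are thus partitioned into nonempty sets $U(\Gamma)$.

Define the degree of a cone of dimension $d$ with Hilbert series $P(x)$ as the positive number $\lim_{x\to1}(1-x)^dP(x)$. A hyperplane of $\ft$ has degree $1$. Taking the degree of the divisor of $\Delta_b^v$ and using (6), we find
\begin{equation}
(\deg\Gamma)\,\delta_v=\sum_{\alpha\in U(\Gamma)}\alpha,\qquad\text{and hence}\qquad\sum_\Gamma\deg\Gamma=1 .
\end{equation}
If $\Gamma$ does not dominate $\ft$, its image is a hyperplane. Then $U(\Gamma)$ is a single label, which by (8) is proportional to $\delta_v$. There are at least two non-proportional labels, so some $\Gamma$ dominates $\ft$.

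For this $\Gamma$ we have $\C[t]\subset\cO(\Gamma)$. Suppose $f\in\cO(\Gamma)$ is homogeneous and not in $\C[t]$. It satisfies an irreducible relation $a(t)f^e+\cdots=0$, with $e>1$ or $\deg a>0$. The subring $\C[t,f]$ then has degree $e+\deg a/\deg f>1$, contradicting (8). So $\Gamma\cong\ft$, and by (8) there is no other component. Finally, $Z_v$ is a generically reduced local complete intersection, hence reduced. This completes the induction.

It follows that $Z$ is finite over $\ft$. It is defined by $\ell$ equations in $Y\times\ft$, so these form a regular sequence and $\cO(Z)$ is free over $\C[t]$. By Lemma 2(i), restriction to the $\overline Z_v$ embeds $\cO(Z)$ in $\C[t]^V$. By Lemma 2, its localization at each prime of height one is given by the congruences of Fact 2. A free module is the intersection of these localizations, so $\cO(Z)=H$. By (7), $p_\lambda$ corresponds to $\lambda$. \qed

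\smallskip
\textbf{Proof of Theorem 2.} Modulo $(z,q,\epsilon)$, the complex defining $\mathcal E$ is the Koszul complex of the regular sequence just found. It resolves the free $\C[t]$-module $H$. By the local criterion of flatness, the $\varphi_j$ form a basis of $\mathcal E$ modulo any power of $(z,q,\epsilon)$. In particular they are independent in $\mathcal E$.

Modulo $(q,\epsilon)$, a homogeneous $f\in\C[c,t]$ is equivalent to a combination of the $\varphi_j$ plus $z$ times a polynomial of smaller degree. Since degrees in $\C[c,t]$ are nonnegative, this reduction terminates. So the $\varphi_j$ span $\mathcal E$ modulo $(q,\epsilon)$, and hence span $\mathcal E$.

The twisted differential is the conjugate of $z\,d$ by $e^{(F+\Phi)/z}\Delta_{\rho^\vee}$. Conjugate in the same way $z$ times the Lie derivatives along $D_\lambda+\partial_\lambda$ and $\partial/\partial\epsilon_j$. We have $(D_\lambda+\partial_\lambda)F=p_\lambda$, and $\Delta_{\rho^\vee}\Omega$ has weight zero, because $\Omega$ has weight $-\sum\beta_k$. So we obtain commuting endomorphisms of the complex, given in top degree by $\nabla_\lambda$ and $\nabla_j$. Conjugating the substitution $t\mapsto t-zb$ gives $\bS_b$, which therefore commutes with them. Put $E=\mathcal E/(\epsilon)\mathcal E$. Condition (b) is Theorem 1.

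Next we find the eigenvalues in (a). Fix $v\in V$. The isotropy algebras $\fn_-\cap\Ad(g)\fb$ along $O_v$ are nilpotent, so their determinant bundle has an $N_-$-invariant generator. Contracting $\Omega$ with it gives a volume form $\Omega_v$ on $R_v$. By invariance, for $\theta\in\cL$ the divergence of $\theta$ with respect to $\Omega$ restricts to the divergence of $\theta|_{R_v}$ with respect to $\Omega_v$. The weight of $\Omega_v$ is $w^{-1}\rho^\vee-v^{-1}\rho^\vee$, so $\Delta^v_{\rho^\vee}\Omega_v$ has weight zero. Consider the formal stationary phase expansion
\[
f\longmapsto\int f\,e^{F_v/z}\,\Delta^v_{\rho^\vee}\Omega_v
\]
at the nondegenerate critical point of $F_v$ over $\C(t)$. After removing the usual prefactor, it is a nonzero linear map $E/(q)E\to\C(t)[[z]]$. It kills $z\partial_\lambda f+(\partial_\lambda F_v)f$, by integration by parts. By (7), it is an eigenfunctional of $\nabla_\lambda$ with eigenvalue $\lambda_v$. As the rank is $|V|$, these are all the eigenvalues.

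It remains to show that $\bS_b$ is bijective on $E[q^{-1}]$. Let $\Theta$ be its determinant in the basis $\varphi_j$, and let $B_\lambda$ be the matrix of $\nabla_\lambda$. Modulo $z$, $\Theta$ is the norm of $\Delta_b$. By (5), this norm divides a monomial in $q$. Since $\bS_b$ commutes with $\nabla_\lambda$,
\[
D_\lambda\log\Theta=z^{-1}\bigl(\operatorname{tr}B_\lambda(t-zb)-\operatorname{tr}B_\lambda(t)\bigr).
\]
The right side lies in $\C[t,z][[q]]$, and at $q=0$ it is a constant. Hence $\Theta$ is the product of a monomial in $q$, a unit, and a homogeneous polynomial $f(t,z)$. Setting $z=0$ shows that $f(t,0)$ is a nonzero constant. So $f$ is constant, and (c) holds. \qed

\smallskip
For Theorem 3 we need the following result. It is \cite[Theorem 3.14]{I1}, specialized to our $X$ and to $\tau=0$.

\begin{iritani}
For each cocharacter $b$ of $T$, the operator
\[
\bS'_b:(f_v)\longmapsto\bigl(q^{d_v(b)}\gamma_{b,v}\,f_v(t-zb)\bigr)
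\]
preserves $S_0\bigl(H[z][[q]][q^{-1}]\bigr)$.
\end{iritani}

Applying this to $b$ and $-b$ shows that $H[z][[q]]$, with $\nabla_\lambda=zD_\lambda+\lambda*_0$, is admissible.

\smallskip
\textbf{Proof of Theorem 3.} Fix an ample $\lambda$. For each $v$, choose a homogeneous joint eigenfunctional $L_v^0:E/(q)E\to\C[t,z]$, with eigenvalues $\mu_v$, whose values have no common factor. It extends uniquely to $L_v:E\to K[[q]]$ with $L_v\nabla_\mu=(zD_\mu+\mu_v)L_v$ for all $\mu$. To see this, solve the equation for $\lambda$ order by order in $q$; the other equations follow by commutativity. The only denominators in the recursion are
\begin{equation}
z\langle\lambda,d\rangle+\lambda_v-\lambda_u,\qquad u\in V,\quad d\ne0\text{ effective}.
\end{equation}
The operator $L\bS_bL^{-1}$ commutes with $zD_\mu+\mu$ for all $\mu$. Comparing coefficients shows that it has the form
\[
(f_v)\longmapsto\bigl(q^{d_v(b)}\sigma_{b,v}\,f_v(t-zb)\bigr)
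\]
with $\sigma_{b,v}\in K^*$ homogeneous. We determine $\sigma_{b,v}$ from its divisor. For an irreducible $\pi\in\C[t,z]$, let $\cO_\pi\subset K$ be its local ring.

\emph{Step 1: the divisor $z=0$.} Over $\cO_z[[q]]$, the module $E$ is a direct sum of $\nabla$-stable modules $E_v$ of rank one. Indeed, diagonalizing order by order requires dividing only by the forms (9) with $u\ne v$, and these are units. The functional $L_u$ kills $E_v$ for $u\neq v$, so $\bS_b$ acts bijectively on each $E_v[q^{-1}]$. Compare the lowest terms in $q$. We find that $\sigma_{b,v}$ is a unit in $\cO_z$, and that
\begin{equation}
\bS_b\text{ acts on }(E_v/zE_v)[q^{-1}]\text{ by }\ q^{d_v(b)}\bigl(\sigma_{b,v}|_{z=0}+O(q)\bigr).
\end{equation}

\emph{Step 2: the other divisors.} For $\pi\ne z$, let $M_\pi$ be the $\cO_\pi[[q]][q^{-1}]$-module generated by $L(E)$. Call it \emph{standard} if it consists of all the vectors regular along $\pi$. It is standard unless $\pi=\chi+kz$, with $\chi$ a primitive character and $k\in\mathbb Q$. Indeed, in all other cases $L$ is regular, and the $L_v^0$ have distinct eigenvalues modulo $\pi$ and so form a basis.

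Let $\pi=\chi+kz$. By Fact 3, congruence of the $\lambda_v$ modulo $\chi$ divides $V$ into singletons and pairs. Order each pair $(v,u)$ so that $\lambda_v-\lambda_u$ is a positive multiple of $\chi$. We claim that $M_\pi$ is a direct sum over these classes. Each summand is standard, except that for a pair it may be
\[
\begin{array}{ll}
\{f_u,\ f_v\text{ regular},\ \ f_v\equiv\omega f_u\}&\text{if }k=0,\\[2pt]
\{f_u,\ \pi f_v\text{ regular},\ \ \pi f_v\equiv\omega q^df_u\}&\text{if }k>0,
\end{array}
\]
or, if $k<0$, the second module with $u$ and $v$ interchanged. Here $\omega\in\cO_\pi^*$, and the congruences are modulo $\pi$. In these cases we say that the pair is \emph{linked at} $\pi$.

Suppose $k=0$. Then $L$ is regular. The image of $L^0$ over $\cO_\pi$ splits according to the eigenvalues of $\nabla_\lambda$ modulo $\pi$. For a pair, the summand projects onto both factors and is stable under multiplication by $(0,\pi)$. So it is either standard or given by a congruence $f_v\equiv\omega f_u$. In the latter case, $L_v-\omega L_u$ is, modulo $\pi$, a solution without constant term. It vanishes, since no form (9) is divisible by $\pi$. The claim follows by Nakayama's lemma.

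Suppose $k>0$; the case $k<0$ is symmetric. Then $L^0$ is invertible over $\cO_\pi$. A form (9) is divisible by $\pi$ only for an ordered pair $(v,u)$, and only for one value of $\langle\lambda,d\rangle$. So $L_u$ is regular, and $L_v$ has at most a simple pole. Modulo $\pi$, the functional $\pi L_v$ solves the equations for all $\mu$, and its lowest terms are joint eigenfunctionals. They therefore reduce to a multiple of $q^dL_u^0$, for the unique $d$ with $z\langle\mu,d\rangle+\mu_v\equiv\mu_u$ for all $\mu$. Subtracting the same multiple of $q^dL_u$ leaves a solution which vanishes by the recursion. Thus either $L_v$ is regular, or $L_v-\omega q^dL_u/\pi$ is regular for some unit $\omega$. This proves the claim.

Every edge, with label $\alpha$, is linked at $\pi=\alpha$. Suppose not, and let $v$ be one of its ends. The projector of $E/(q)E$ onto the $v$th eigenline is then regular along $\alpha$. So the endomorphism $\prod_{u\ne v}(\nabla_\lambda-\lambda_u)$ is divisible by $\alpha$. By (b), the class $\prod_{u\ne v}(\lambda-\lambda_u)$ is divisible by $\alpha$ in $H$. The quotient is supported at $v$, and by Fact 3 its value there is prime to $\alpha$. This contradicts Fact 2.

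\emph{Step 3: there are no other links.} For $u\ne v$, let $\chi_{vu}$ be the primitive character that is a positive multiple of $\lambda_v-\lambda_u$. A pair is linked exactly when its summand is not a direct sum of coordinate submodules. The diagonal operator $L\bS_bL^{-1}$ carries $M_\pi$ onto $M_{\pi(t-zb)}$. So whether $(v,u)$ is linked at $\chi_{vu}+kz$ depends only on $k$ modulo $\Z$. Let $n_{uv}=n_{vu}$ be the number of linked classes in $\mathbb Q/\Z$. It is finite by (9).

The $v$th coordinate of $M_\pi$ has a pole precisely when $\pi=\chi_{vu}+kz$ with $k>0$ in a linked class. Comparing $v$th coordinates, we see that $\sigma_{b,v}$ is a constant times
\begin{equation}
\prod_{u\ne v}\frac{\prod_{k\le0}(\chi_{vu}+kz)}{\prod_{k\le-\chi_{vu}(b)}(\chi_{vu}+kz)},
\end{equation}
where $k$ runs over the rational numbers in the linked classes of $(v,u)$. So $\deg\sigma_{b,v}=\sum_un_{uv}\chi_{vu}(b)$. On the other hand, $\deg q^{d_v(b)}$ is minus the sum of the tangent weights at $v$, evaluated on $b$, plus a term independent of $v$.

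Put $n'_{uv}=n_{uv}-1$ for edges, and $n'_{uv}=n_{uv}$ for other pairs. These numbers are nonnegative by Step 2. Since $\bS_b$ is homogeneous, the character $\sum_un'_{uv}\chi_{vu}$ is independent of $v$. Its sum over all $v$ is zero by antisymmetry, so it vanishes. Fact 3 now gives $n'_{uv}=0$ for all pairs.

Hence the linked pairs are exactly the edges, and they are linked at $\alpha+kz$ for $k\in\Z$ only. By (11), $\sigma_{b,v}=\nu_v(b)\gamma_{b,v}$ with $\nu_v(b)\in\C^*$.

\emph{Step 4: normalization.} By Steps 2 and 3, $\det L^0$ is a constant times the product of the labels of all edges. By Fact 2, so is the determinant of the inclusion $H\subset\C[t]^V$. Modulo $z$, the functional $L_v^0$ is a nonzero polynomial multiple of restriction to $v$. These multiples must therefore be constants, and we scale them to be $1$. Then each $L_v^0$ has degree zero, and takes the value $1$ on the element of degree zero lifting $1\in H$. So $\omega\equiv1$ whenever $k=0$. The free modules $L^0(E/(q)E)$ and $H[z]$ now agree in codimension one, and hence are equal.

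Let $M'_\pi$ be the modules attached in the same way to $S_0$. We have just shown that $M_\alpha=M'_\alpha$ for every label $\alpha$. The operators $\bS_b$ commute, by their diagonal form, so we can extend $\bS_b$ and $\nu_v(b)$ multiplicatively to all cocharacters. Consider an edge joining $u$ and $v$, with label $\alpha$. If $\alpha(b)=0$, both $L\bS_bL^{-1}$ and $\bS'_b$ preserve $M_\alpha$, so $\nu_u(b)=\nu_v(b)$. As real roots are primitive, $\nu_u/\nu_v$ has the form $b\mapsto a^{\alpha(b)}$ for some $a\in\C^*$.

The characters $b\mapsto\kappa^{d_v(b)}$ satisfy the same edge conditions, and $d_{s_i}(b)=\alpha_i(b)\alpha_i^\vee$. So we can choose $\kappa$ such that $\nu_v=\nu_e\kappa^{d_v}$ for $\ell(v)\le1$. This equality holds for all $v$, by induction on length. Indeed, if a reduced word for $v$ begins with $s_is_j$, then two edges go down from $v$ with labels $\alpha_i$ and $s_i\alpha_j$. These are part of a basis of the root lattice, so the two edge conditions force $\nu_v=\nu_e\kappa^{d_v}$. This proves the formula for $\bS_b$, with $\nu=\nu_e$.

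Finally, let $\kappa=1$. Then $L\bS_bL^{-1}=\nu(b)\bS'_b$, and shifting gives $M_{\alpha+kz}=M'_{\alpha+kz}$ for all labels $\alpha$ and all $k\in\Z$. For every other $\pi\ne z$, both modules are standard. So the coefficients of $S_0^{-1}L$ have poles only along $z=0$. \qed

\smallskip
\textbf{Proof of Theorem 4.} Apply Theorem 3 to $E=\mathcal E/(\epsilon)\mathcal E$. We first show that $\kappa=1$.

Over $\C(t)[[q]]$, the ring $E/zE$ is a product of branches indexed by $V$. By (10), the value of $\Delta_b$ on the branch $v$ has lowest term
\begin{equation}
\nu(b)(\kappa q)^{d_v(b)}\prod_\chi\chi^{\chi(b)},
\end{equation}
where $\chi$ runs over the tangent weights at $v$. The tangent weights at $w$ are $\chi_j=w\beta_j^\vee$.

We compute the branch $w$ in the chart $n=\exp(a_1e_{-i_1})\cdots\exp(a_\ell e_{-i_\ell})$. Use the $SL_2$ identity
\[
\exp(ae_{-i})=\exp(a^{-1}e_i)\,\dot s_i\,a^{\alpha_i}\exp(a^{-1}e_i),
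\]
and move the factors from $\check B$ to the right. This gives
\[
c_k=a_k^{-1}\prod_{j<k}a_j^{-\langle\beta_j^\vee,\beta_k\rangle}+f_k(a_1,\dots,a_{k-1}),\qquad
\psi_i=\sum_{i_j=i}a_j,\qquad
\Delta_b=\prod_ja_j^{\chi_j(b)},
\]
with Laurent polynomials $f_k$. In particular the chart is \'etale over $R_e$. Put $\bar a_j=q_{i_j}a_j$. Up to terms independent of $\bar a$,
\[
F=\sum_j(\bar a_j-\chi_j\log\bar a_j)+\sum_{k\in C}q^{\beta_k}c_k(\bar a).
\]
This function has a unique critical point with $\bar a_j=\chi_j+O(q)$, given by power series in the $q^{\beta_k}$, $k\in C$. At this point all the $c_k$ are $O(q)$, so it is the branch $w$.

Fix $k\in C$, put $u=ws_{\beta_k}$, and choose $b$ with $\chi_k(b)=1$. Consider the function $\Sigma=\prod_j\bar a_j^{\chi_j(b)}$, which is $\Delta_b$ times a monomial in $q$. On the branch $w$ its lowest term is $\prod_j\chi_j^{\chi_j(b)}$. By Fact 4, its coefficient of $q^{\beta_k}$ comes only from the first-order term in $q^{\beta_k}c_k$. Solving the critical equations to that order shows that this coefficient has polar part $\Pi/\chi_k$ along $\chi_k=0$, where
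\[
\Pi=\prod_{j\ne k}\chi_j^{\chi_j(b)}\prod_{j<k}\chi_j^{-\langle\beta_j^\vee,\beta_k\rangle}.
\]
The tangent weights at $u$ are $-\chi_k$, the $\chi_j-\langle\beta_j^\vee,\beta_k\rangle\chi_k$ for $j<k$, and the $\chi_j$ for $j>k$. Also $d_u(b)-d_w(b)=\beta_k$. By (12), the value of $\Sigma$ on the branch $u$ begins with $q^{\beta_k}$, and its coefficient has polar part $-\kappa^{\beta_k}\Pi/\chi_k$.

Over $\C[t]_{(\chi_k)}[[q]]$, the branches $u$ and $w$ together form a direct factor of $E/zE$, by Fact 2 and lifting of idempotents. By (5), the trace of $\Sigma$ on this factor has no pole along $\chi_k=0$. So the two polar parts cancel, and $\kappa^{\beta_k}=1$. Fact 4 gives $\kappa=1$.

We next construct $\tau$. Let $\mathfrak m=(q,\epsilon)$, and identify $\mathcal E$ with $H[z][[q,\epsilon]]$ by a homogeneous isomorphism lifting $L^0$. Put $L^\epsilon(f)=L(e^{\Phi/z}f)$. This map is well defined on $\mathcal E$. It carries $\nabla_\lambda$ to $zD_\lambda+\lambda$, and $\nabla_j$ to $z\,\partial/\partial\epsilon_j$. For any $\tau\in\mathfrak mH[[q,\epsilon]]$, put
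\[
\Psi_\tau=S_\tau^{-1}L^\epsilon .
\]
The differential equation for $S_\tau$ shows that the coefficients of $S_0^{-1}S_\tau$ lie in $\operatorname{End}(H)[z^{-1}]$. So by Theorem 3 the coefficients of $\Psi_\tau$ lie in $\operatorname{End}(H)[z,z^{-1}]$, and $\Psi_\tau\equiv1\bmod\mathfrak m$. Moreover, $\Psi_\tau$ carries $\nabla_\lambda$ and $\nabla_j$ to
\begin{equation}
zD_\lambda+(\lambda+D_\lambda\tau)*_\tau\qquad\text{and}\qquad
z\frac{\partial}{\partial\epsilon_j}+\frac{\partial\tau}{\partial\epsilon_j}*_\tau .
\end{equation}

Start with $\tau=0$, and suppose inductively that $\Psi_\tau$ has no pole at $z=0$ modulo $\mathfrak m^n$. Let $\Psi'$ be the coefficient in $\Psi_\tau$ of a monomial $q^d\epsilon^k$ of order $n$. By (13), the operators
\[
z\langle\lambda,d\rangle\Psi'+[\lambda,\Psi']\qquad\text{and}\qquad zk_j\Psi'
\]
have no pole at $z=0$. Take $\lambda$ ample and use the basis of fixed points. The off-diagonal entries of $\Psi'$ are then regular, and the diagonal entries have at most a simple pole. So the polar part of $\Psi'$ is $z^{-1}$ times a diagonal endomorphism of $H$. Such an endomorphism is multiplication by a class $a\in H$.

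Replacing $\tau$ by $\tau+q^d\epsilon^ka$ changes $\Psi_\tau$ by $-q^d\epsilon^ka/z$ modulo $\mathfrak m^{n+1}$, and so removes this pole. In the limit we obtain a series $\tau$, homogeneous of degree $1$, for which $\Psi_\tau$ is an isomorphism $\mathcal E\to H[z][[q,\epsilon]]$. For the monomial $\epsilon_j$ the class $a$ is $\varphi_j$. This gives the stated congruence, and (13) gives the assertion about connections.

Now set $z=0$. Then $\Psi_\tau$ is a linear isomorphism $\mathcal A\to H[[q,\epsilon]]$, and it carries multiplication by $\varphi_j$ to $(\partial\tau/\partial\epsilon_j)*_\tau$. The $\varphi_j$ form a basis of $\mathcal A$, and the $\partial\tau/\partial\epsilon_j$ form a basis of $H[[q,\epsilon]]$. So conjugation by $\Psi_\tau$ identifies the two algebras of multiplication operators. This proves (i).

Part (ii) follows from (i) and the formal implicit function theorem.

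For (iii), set $\epsilon=0$. All the $q_i$ have positive degree, so the series $\tau(q,0)$, which has degree $1$ and vanishes at $q=0$, is a multiple of the unit class. Thus $*_\tau$ is the small quantum product. The isomorphism in (i) is homogeneous and all the remaining variables have positive degree. It therefore restricts to an isomorphism $A\cong QH_T^*(X)$. \qed

\smallskip
\textbf{Remark 4.} The series $\tau$ can be computed from $F$ alone. The map $L^\epsilon$ is obtained by the recursion with denominators (9), and $L^\epsilon=S_\tau\Psi_\tau$ is its Birkhoff factorization in $z$. Then $\tau$ is the coefficient of $z^{-1}$ in $S_\tau(1)$.

\begin{thebibliography}{HLYZZ}
\bibitem[Ba]{Ba} V. Batyrev, \emph{Quantum cohomology rings of toric manifolds}, Ast\'erisque 218 (1993).
\bibitem[CK]{CK} L. Chen and E. Kalashnikov, \emph{Quantum cohomology of quiver Schubert varieties}, arXiv:2612.15374.
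\bibitem[Ch1]{Ch1} C. H. Chow, \emph{On D. Peterson's presentation of quantum cohomology of $G/P$}, arXiv:2210.17382.
\bibitem[Ch2]{Ch2} C. H. Chow, \emph{The $D_\hbar$-module mirror conjecture for flag varieties}, arXiv:2311.15523.
\bibitem[CF]{CF} I. Ciocan-Fontanine, \emph{Quantum cohomology of flag varieties}, Internat. Math. Res. Notices (1995).
\bibitem[G]{G} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996).
\bibitem[GK]{GK} A. Givental and B. Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. 168 (1995).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Equivariant cohomology, Koszul duality, and the localization theorem}, Invent. Math. 131 (1998).
\bibitem[HLYZZ]{HLYZZ} T. Hinault, C. Li, T. Y. Yu, C. Zhang and S. Zhang, \emph{Unfolding of equivariant F-bundles and application to the mirror symmetry of flag varieties}, arXiv:2505.09950.
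\bibitem[I1]{I1} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem[I2]{I2} H. Iritani, \emph{A mirror construction for the big equivariant quantum cohomology of toric manifolds}, Math. Ann. 368 (2017).
\bibitem[Ki]{Ki} B. Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999).
\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem[Ku]{Ku} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. 204, Birkh\"auser, 2002.
\bibitem[LRY]{LRY} C. Li, K. Rietsch and M. Yang, \emph{A Peterson program for general Schubert varieties and mirror symmetry}, arXiv:2609.30242.
\bibitem[LSXY]{LSXY} C. Li, J. Song, R. Xiong and M. Yang, \emph{Quantum Schubert calculus for smooth Schubert divisors of $F\ell_n$}, arXiv:2509.17857.
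\bibitem[R]{R} K. Rietsch, \emph{A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$}, Adv. Math. 217 (2008).
\end{thebibliography}

\end{document}
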